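\documentclass{article}

\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{indentfirst}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{mythm}{Theorem}[section]
\newtheorem{myprop}[mythm]{Proposition}
\newtheorem{mylemma}[mythm]{Lemma}
\newtheorem{mycor}[mythm]{Corollary}
\newtheorem{mydef}[mythm]{Definition}
\newtheorem{myquest}[mythm]{Question}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{remark}
\newtheorem*{myrmk}{Remark}

\newcommand{\bZ}{\mathbb Z}
\newcommand{\fI}{\mathfrak I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\gen}[1]{\langle#1\rangle}
\newcommand{\norm}[1]{\|#1\|}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
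\DeclareMathOperator{\Tw}{Tw}
\DeclareMathOperator{\rank}{rank}

\title{Irreducible components of systems of equations\\ in free and hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $\Gamma$ be a finitely generated free group, or more generally a torsion-free hyperbolic group. The degree $d$ of a system of equations over $\Gamma$ is the number of occurrences of the variables. We prove that the set of solutions has at most $2^{Cd^5}$ irreducible components, where $C$ depends only on $\Gamma$. The bound counts the infinite components as well as the finite ones, and it does not involve the coefficients. Over a free group, the solutions are covered by this many irreducible sets, inside each of which any two solutions are joined by a chain of one-parameter deformations.

It follows that a group with a presentation of length $d$ has at most $2^{Cd^5}$ maximal limit quotients. It also follows that the expressions of an element of a free group as a product of $g$ commutators fall into at most $2^{Cg^5}$ classes under fractional Dehn twists. For the classes counted by M.~Bestvina and M.~Feighn, Z.~Sela had proved that a bound exists, and they had shown that it is at least $2^g$. The proof is based on Stallings folding operations, performed one scale at a time.
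\end{abstract}

\section{Introduction}

A non-zero polynomial of degree $d$ over a field has at most $d$ roots. In several variables the zeros of a system need not be isolated, and one counts irreducible components instead. B\'ezout's inequality bounds their number by the product of the degrees, whatever the coefficients are (see \cite{Heintz}). This paper proves an inequality of this kind for groups.

Let $\Gamma$ be a group and let $F(X)$ be the free group on a finite set $X$ of variables. An \textbf{equation} is an element of $\Gamma*F(X)$. Following D.~Ascari \cite{Ascari1}, its \textbf{degree} is the number of letters from $X^{\pm1}$ in its cyclic reduction, so that coefficients of any length cost nothing. The degree of a finite system $E$ is the sum of the degrees of its equations, and $\Sol(E)\subseteq\Gamma^X=\Hom(F(X),\Gamma)$ is its set of solutions. These sets generate the closed sets of the \textbf{Zariski topology} \cite{BMR}.

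Each tuple $g\in\Gamma^X$ has an \textbf{ideal} $\fI_g$, consisting of the equations that it satisfies. For free groups, and with coefficients restricted to a subgroup, these ideals were studied by A.~Rosenmann and E.~Ventura \cite{RV} and by Ascari \cite{Ascari1,Ascari2}, who determined which degrees occur in them. We ask the converse question: what does the degree say about the tuples whose ideal contains a given system $E$? The intersection of these ideals is the radical of $E$, and the minimal prime ideals over it correspond to the irreducible components of $\Sol(E)$.

Over a free group there are finitely many components \cite{Guba,BMR}, and the solutions are described by Makanin--Razborov diagrams \cite{Makanin,Razborov,KM98,Sela1}. The same is true over a torsion-free hyperbolic group \cite{Sela7}. Independence from the coefficients is a much more delicate matter. The basic result is the following theorem, which is one of the main steps in Sela's quantifier elimination. We give it in the form of \cite[Theorem 1.1]{BF}; see \cite{KM06} for the counterpart in the work of O.~Kharlampovich and A.~Myasnikov.

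\begin{mythm}[Sela \cite{Sela3}]\label{sela}
Let $F$ be a non-abelian free group, and let $G$ be a finitely generated group which is freely indecomposable relative to a finitely generated subgroup $P$. There are a number $N(G,P)$ and finitely many proper quotients of $G$ with the following property. Among the extensions to $G$ of any homomorphism $P\to F$, there are at most $N(G,P)$ equivalence classes, under a suitable twisting relation, in which no member factors through one of these quotients.
\end{mythm}

The proof is by a limiting argument and gives no value for $N(G,P)$. M.~Bestvina and M.~Feighn \cite{BF} showed that $N(G,P)\ge2^g$ for the surface of genus $g$ relative to its boundary. The explicit upper bounds that we know of depend on the lengths of the coefficients. For one equation of length $n$ in one variable, R.~Ferens and A.~Je\.z \cite{FJ} cover the solutions by $O(n^2)$ points and cosets of cyclic groups. In several variables, V.~Diekert, A.~Je\.z and W.~Plandowski \cite{DJP} describe the solutions by a graph of size exponential in the length, but this is not a decomposition into irreducible sets. We know of no earlier explicit bound on the number of components of a general system, even in terms of its length.

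\

A \textbf{line} is a set of tuples $\{h_n:n\in\bZ\}$ whose coordinates have the form $a_0u_1^{k_1n}a_1\cdots u_s^{k_sn}a_s$, with the $a_i,u_i,k_i$ fixed. A set $W$ is \textbf{connected by lines} if any two of its points are joined by a finite chain of lines contained in $W$.

\begin{introthm}[See Theorem \ref{main}]\label{introA}
There is an absolute constant $C$ such that the solution set of any system of degree $d$ over a finitely generated free group is a union of at most $2^{Cd^5}$ sets, each of which is irreducible and connected by lines. In particular it has at most $2^{Cd^5}$ irreducible components.
\end{introthm}

\begin{introthm}[See Theorem \ref{hyperbolic}]
For every torsion-free hyperbolic group $\Gamma$ there is a constant $C_\Gamma$ such that the solution set of any system of degree $d$ over $\Gamma$ has at most $2^{C_\Gamma d^5}$ irreducible components.
\end{introthm}

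For systems without coefficients, this bounds the first level of the Makanin--Razborov diagram.

\begin{introthm}[See Corollary \ref{limitquotients}]
A finitely presented group whose relators have total length $d$ has at most $2^{C_\Gamma d^5}$ maximal fully residually $\Gamma$ quotients.
\end{introthm}

Since the sets in Theorem \ref{introA} are connected by lines, we also get an upper bound for the quantity studied by Bestvina and Feighn.

\begin{introthm}[See Theorem \ref{surfaces}]
There is an absolute constant $C$ such that, for every element $c$ of a finitely generated free group, the solutions of $[x_1,y_1]\cdots[x_g,y_g]=c$ fall into at most $2^{Cg^5}$ classes under fractional Dehn twists.
\end{introthm}

\

The proof of Theorem \ref{introA} has two parts. In Section \ref{SectionFolding} the coefficients are short. We write a solution on a graph and fold it gradually. At level $p$, two edges may be identified only if they have the same surroundings, which extend on each side as far as the word has a period at most $p$. At every level the system is then expressed by short relators in the fundamental group of the graph. As in \cite{Ascari1}, we separate the folding operations which preserve the rank from those which do not. There are few of the second kind. A stretch of operations of the first kind, however long, is an isomorphism carrying one short list of words to another, and up to Dehn twists there are few of these.

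In Section \ref{SectionCoefficients} the coefficients are arbitrary, and we argue by induction on the number of equations of degree three. We change variables to make the coefficients as simple as possible. We then cut each solution into long parts which look like the coefficients, and the gaps between them. The long parts solve a system with short coefficients over a new free group. The gaps solve a system with fewer equations of degree three, since otherwise the coefficients could have been made simpler.

Several ingredients have well-known models. Covering a solution by parts of the coefficients is central in \cite{Sela3}. Counting the triangles which survive a cut goes back to \cite{Dunwoody,Delzant}. Factorizations decided by local surroundings, and the replacement of powers by letters, are used for word equations in \cite{Plandowski,Jez}. Our markers resemble the synchronizing sets of \cite{KK}, and our lifted systems have the shape of those in \cite{RS}.

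\

Section \ref{SectionApplications} contains the proofs of the other three theorems. The examples in Section \ref{SectionExamples} show that the number of components can be exponential in $d$. We do not expect the exponent $5$ to be optimal, and we do not obtain a polynomial bound when the number of variables is fixed.

\section{Preliminaries and notations}\label{Preliminaries}

Free groups come with a basis, and their elements are identified with reduced words. They are finitely generated, apart from two auxiliary alphabets of which we will retain finitely many letters. In Sections \ref{Preliminaries}--\ref{SectionCoefficients}, all constants implied by $O(\cdot)$ are absolute.

\subsection{Pieces}

A word has period $q\ge1$ if any two of its letters at distance $q$ are equal. A \textbf{$p$-piece} is a reduced word with a period $q\le p$; for example, every reduced word of length at most $p$ is one. Let $\norm{w}_p$ be the least number of $p$-pieces whose concatenation is $w$. It is invariant under inversion and does not increase when we pass to a subword. Hence $\norm{uv}_p\le\norm u_p+\norm v_p$ for all group elements $u,v$.

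\begin{mylemma}\label{pieces}
(i) A subword of length at least $2p$ of a $p$-piece has the same least period as the piece. If two $p$-pieces in a reduced word overlap in at least $2p$ letters, their union is a $p$-piece.

(ii) A reduced word which is not a $p$-piece has a subword of length at most $2p+1$ which is not a $p$-piece.

(iii) If a reduced word is not a $p$-piece, any two of its occurrences in another word are more than $p$ apart.
\end{mylemma}
\begin{proof}
By the theorem of Fine and Wilf \cite{FW}, a word with periods $q,q'$ and length at least $q+q'$ has period $\gcd(q,q')$. This gives (i). For (ii), take a shortest subword which is not a piece, and apply (i) to its two maximal proper subwords. For (iii), two occurrences at distance $q$ force the period $q$.
\end{proof}

\subsection{Power words}

A \textbf{power word} is an expression $w(n)=a_0u_1^{e_1(n)}a_1\cdots u_s^{e_s(n)}a_s$, where the $a_i$ and the \textbf{bases} $u_i$ are group elements, and the $e_i:\bZ^m\to\bZ$ are affine functions. A \textbf{linear family} is a set of homomorphisms $\{\sigma_n:n\in\bZ^m\}$ between two free groups such that the image of each generator is a power word in $n$. A line is a linear family with $m=1$.

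In a torsion-free hyperbolic group, non-trivial elements have cyclic centralizers. Thus we can replace the bases by their roots, absorb constant powers into the $a_i$, and merge neighbouring powers, until the following holds: each $u_i$ is non-trivial, no $e_i$ is constant, and $u_i$ does not commute with $a_iu_{i+1}a_i^{-1}$. We call such a power word \textbf{simplified}. A simplified power word with $s\ge1$ is non-trivial whenever all the $|e_i(n)|$ are large enough (see \cite{Baumslag} for free groups and \cite{Olshanskii} in general). So a power word in one parameter is trivial either for all $n$ or for finitely many. In a free group we need a quantitative statement, in which the lengths of the $a_i$ play no role.

\begin{mylemma}\label{exponents}
Consider a set of power words in $m$ parameters over a free group, each with at most $s\ge1$ powers, and with bases of length at most $l\ge1$. The set of $n\in\bZ^m$ at which they are all trivial is a union of at most $(5sl)^m$ cosets of subgroups.
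\end{mylemma}
\begin{proof}
Suppose that one of the words, say $w$, is not identically trivial on a coset $Z$. By induction on the rank, it is enough to cover its zeros in $Z$ by $5sl$ cosets of smaller rank. Simplify $w$ on $Z$; the bases still have translation length at most $l$ in the Cayley tree. If no power remains, there are no zeros.

Otherwise, let $s$ now be the number of remaining powers. Let $A_i$ be the axis of $u_i$ translated by $a_0u_1^{e_1}\cdots a_{i-1}$, and put $A_0=\{1\}$ and $A_{s+1}=\{w(n)\}$. Consecutive axes overlap in length less than $2l$, since they belong to non-commuting elements. So the projections of $A_{i-1}$ and $A_{i+1}$ to $A_i$ are segments of length at most $2l$. Their relative position depends only on $e_i$, and they meet for at most $4l+1$ values of $e_i$.

Suppose that they are disjoint for every $i$. If the projection of $1$ to $A_i$ lies in that of $A_{i-1}$, then every path from $1$ to $A_{i+1}$ passes through it. Hence the projection of $1$ to $A_{i+1}$ lies in that of $A_i$. By induction, $1$ and $w(n)$ have different projections to $A_s$, and $w(n)\ne1$. Thus at every zero some non-constant $e_i$ takes one of at most $5l$ prescribed values.
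\end{proof}

\subsection{Twists}

An automorphism $\tau$ of a free group $\Pi$ is a \textbf{twist} if $n\mapsto\tau^n$ is a linear family. Examples are inner automorphisms, transvections (which multiply one generator by a word in the others), and Dehn twists along splittings over cyclic subgroups. For $H\le\Pi$, let $\Aut_H(\Pi)$ be the group of automorphisms fixing $H$ pointwise, and let $\Tw_H(\Pi)$ be the subgroup generated by the twists that it contains. It is well known that this subgroup has finite index when $H$ is finitely generated. We need to estimate the index.

\begin{mylemma}\label{twists}
If $\Pi$ has rank $r$ and $H$ is finitely generated, then $\Tw_H(\Pi)$ has index at most $2^{O(r^2)}$ in $\Aut_H(\Pi)$.
\end{mylemma}
\begin{proof}
Write $\Pi=\Pi_0*\Pi_1$, where $\Pi_0$ is the smallest free factor containing $H$. It is invariant under $\Aut_H(\Pi)$, and its twists extend to $\Pi$. The group $\Aut_{\Pi_0}(\Pi)$ is generated by transvections and inversions of the generators of $\Pi_1$ \cite{FR}, and the transvections generate a subgroup of index at most $2$. So we may assume that $\Pi=\Pi_0$, and also that $r\ge2$.

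We use the canonical cyclic JSJ decomposition $\Lambda$ of $\Pi$ relative to $H$, and the image $\cO$ of $\Aut_H(\Pi)$ in $\Out(\Pi)$. The following facts are in \cite[Sections 3 and 4]{GL}. The decomposition is minimal and $\cO$-invariant. Each edge joins a cyclic vertex group to a non-abelian one, which is either rigid or a surface group. Let $\cO^0\le\cO$ be the subgroup acting trivially on the underlying graph. The image of $\cO^0$ in $\Out(G_v)$ is finite if the vertex group $G_v$ is cyclic or rigid, and consists of mapping classes if it is a surface group. An element of $\cO^0$ with trivial image in every $\Out(G_v)$ is a product of Dehn twists along edges. Finally, $H$ is elliptic in the splittings given by the edges and by the two-sided simple closed curves in the surfaces, so the corresponding Dehn twists have representatives in $\Tw_H(\Pi)$.

The Euler characteristic gives $\sum_v(\rank G_v-1)=r-1$, so the ranks of the non-abelian vertex groups add up to at most $2r$. Killing these groups and applying Grushko's theorem shows that the graph has first Betti number at most $r$, and at most $r$ cyclic vertices of valence one. Therefore it has $O(r)$ edges, and $\cO^0$ has index $2^{O(r\log r)}$. A finite subgroup of $\Out(G_v)$ embeds in $GL_{\rank G_v}(\bZ/3)$, by \cite{BT} and Minkowski's lemma. For a compact surface with $b$ boundary components, the Dehn twists generate a subgroup of index at most $2^{O(b)}b!$ in the group of outer automorphisms induced by homeomorphisms (see \cite{Lickorish,Korkmaz} for the non-orientable case). Multiplying these bounds, the image of $\Tw_H(\Pi)$ has index $2^{O(r^2)}$ in $\cO$. The kernel of $\Aut_H(\Pi)\to\cO$ consists of inner automorphisms, which are twists.
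\end{proof}

\subsection{Good sets and families}

Fix a free group $F$ and an epimorphism $\pi:F\to\Gamma$ onto a torsion-free hyperbolic group. For Theorem \ref{introA}, take $\pi$ to be the identity. For a free group $\Pi$, we give $\Hom(\Pi,F)$ the topology pulled back from the Zariski topology of $\Hom(\Pi,\Gamma)$. Precomposition with a fixed homomorphism is continuous, and it sends lines to lines.

\begin{mydef}
A subset $W\subseteq\Hom(\Pi,F)$ is \textbf{good} if it is non-empty, irreducible and connected by lines. A set $\Sigma$ of homomorphisms $\Pi'\to\Pi$ between free groups is a \textbf{family} if $W\circ\Sigma=\{h\circ\sigma:h\in W,\ \sigma\in\Sigma\}$ is good for every good $W$.
\end{mydef}

\begin{mylemma}\label{families}
(i) Cartesian products of good sets are good. Compositions of families are families.

(ii) Linear families, and in particular single homomorphisms, are families.

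(iii) The group $\Tw_H(\Pi)$ is a family.

(iv) The set of all homomorphisms $\Pi'\to\Pi$ with prescribed values on part of a basis is a family.
\end{mylemma}
\begin{proof}
We first note that a separately continuous map on a finite product of irreducible spaces has irreducible image. Suppose that the image lies in the union of two closed sets $C_1,C_2$. By induction, once the first coordinate is fixed, the image lies in one $C_i$. The values of the first coordinate for which it lies in $C_i$ form a closed set, and one of these two closed sets is the whole factor.

This gives the irreducibility of products. It also gives that of $W\circ\Sigma$ for a linear family $\Sigma$, because $(h,n)\mapsto h\circ\sigma_n$ is separately continuous on $W\times\bZ^m$ when $\bZ$ has the cofinite topology. In both cases we join two points by lines by changing one coordinate at a time. The statement about compositions follows from the definition.

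An increasing union of good sets is good. For (iii), take a sequence $\tau_1,\tau_2,\dots$ in which every twist fixing $H$ appears infinitely often. Then $W\circ\Tw_H(\Pi)$ is the increasing union of the sets $W\circ\gen{\tau_1}\circ\dots\circ\gen{\tau_j}$. The set in (iv) is an increasing union of linear families: send each unconstrained generator to longer and longer products of arbitrary powers of the generators of $\Pi$.
\end{proof}

In particular $F$ and the cosets of its cyclic subgroups are good subsets of $F=\Hom(\bZ,F)$. Moreover, the image of a good set under a map defined by words with coefficients is good.

\subsection{Triangular systems and their lifts}\label{SubsectionLifts}

A \textbf{triangular system} $E$ over a free group $\Phi$ consists of \textbf{triangles} $xyz=1$ with $x,y,z\in X^{\pm1}$, and of equations $x=c$ with $x\in X$ and a \textbf{coefficient} $c\in\Phi$. Its \textbf{size} is the number of variables plus the number of equations. Given a solution $h$, each triangle has three \textbf{legs} $P,Q,R$, such that $h(x)=PQ^{-1}$, $h(y)=QR^{-1}$ and $h(z)=RP^{-1}$ without cancellation.

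Suppose that we are given a free group $\Phi'$, an element $c'\in\Phi'$ for each coefficient $c$, and elements $\xi,\eta,\zeta\in\Phi'$ for each triangle. The \textbf{lifted system} $E'$ over $\Phi'$ has the equations $x=c'$ and, for each triangle, the equations
$$x=P\xi Q^{-1},\qquad y=Q\eta R^{-1},\qquad z=R\zeta P^{-1},$$
in which $P,Q,R$ are three new variables. We always restrict its solutions to $X$. Let $\cR$ be a set of homomorphisms $\Phi'\to\Phi$ which send each $c'$ to $c$ and kill each product $\xi\eta\zeta$. Multiplying the three equations gives
\begin{equation}\label{lift}
\cR\circ\Sol(E')\subseteq\Sol(E).
\end{equation}
If $E$ has size $N$, then $E'$ becomes triangular of size $O(N)$ after adding variables.

\section{Short coefficients and Stallings folding}\label{SectionFolding}

Most of this section is devoted to the following statement. Throughout, $N\ge2$.

\begin{myprop}\label{short}
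Let $E$ be a triangular system of size at most $N$ over a free group $\Phi$, with coefficients of length at most $2^N$. Then $\Sol(E)$ is a union of at most $2^{O(N^4)}$ families.
\end{myprop}

\subsection{Folding one level at a time}

Fix a solution $h$ and add a variable for each leg. Each triangle is thereby replaced by three equations of the form $x=yz$, which hold without cancellation. Take a rose with one subdivided petal spelling the value of each variable; a trivial value gives a constant petal. In an equation $x=yz$, each of the \textbf{factors} $y,z$ is a petal, traversed in one of the two directions, and it has a \textbf{copy} which is a subpath of $x$.

The \textbf{levels} are the numbers $p_0,p_0/2,\dots,2,1,0$, where $p_0\ge2^N$ is a power of two exceeding the length of every petal. We write $p'$ for the level after $p$. An oriented edge of a petal splits the word read in its direction as $uav$, where $a$ is its letter. For $p\ge1$, its \textbf{$p$-label} is the triple
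$$(\text{longest suffix of $u$ which is a $p$-piece},\quad a,\quad\text{longest prefix of $v$ which is a $p$-piece}).$$
Its $0$-label is $a$. The $p$-label determines the $p'$-label, and also the $p$-label of the reversed edge.

An edge of a factor is \textbf{$p$-interior} if neither $u$ nor $v$ is a $p$-piece; at level $0$ all edges count as interior. A $p$-interior edge has the same $p$-label as its copy. The $p$-interior edges of a factor form a subpath, possibly empty, which grows as $p$ decreases. Choose a vertex of the factor which belongs to all the non-empty ones, and call it the \textbf{midpoint}. For $p\ge1$ the remaining edges are covered by an initial and a final segment, each made of a $p$-piece and one letter. These (at most four) $p$-pieces, and their copies, are called the \textbf{$p$-flaps}. There are $O(N)$ of them in total.

We now define graphs $Y_p$. To get $Y_{p_0}$, identify the midpoint of each factor with its copy. Given $Y_p$ with $p\ge1$, let $S_p\subseteq Y_p$ be the image of the $p$-flaps. Give its edges their $p'$-labels, and perform Stallings folding operations \cite{Stallings} between edges of $S_p$ for as long as possible. No other edges are identified. The result is $Y_{p'}$. By induction, edges of the rose which are identified in $Y_p$ have the same $p$-label, so the construction makes sense.

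\begin{mylemma}\label{interior}
In $Y_p$, every $p$-interior edge is identified with its copy.
\end{mylemma}
\begin{proof}
There are no interior edges at level $p_0$. Assume the statement at level $p$, and walk along the $p'$-interior edges of a factor, starting from the midpoint. Each edge that we meet has the same initial vertex in $Y_{p'}$ as its copy. Either it is $p$-interior, or both edges lie in $S_p$ and have the same $p'$-label. In both cases they are identified.
\end{proof}

All the graphs have rank $O(N)$, and the quotient maps induce epimorphisms $q_p:\pi_1(Y_p)\to\pi_1(Y_{p'})$. The petals remain reduced paths, so only the basepoint can have valence one. Let $\theta:F(X)\to\pi_1(Y_{p_0})$ send each variable to its petal, and let $h_0:\pi_1(Y_0)\to\Phi$ read the letters along a loop. Then
\begin{equation}\label{chain}
h=h_0\circ q_1\circ q_2\circ q_4\circ\dots\circ q_{p_0}\circ\theta.
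\end{equation}

Choose a maximal tree in each $Y_p$, and number and orient the other edges. This identifies $\pi_1(Y_p)$ with a standard free group $F_r$. The \textbf{word} of a path is the sequence of these edges that it crosses. A path which crosses every edge $O(1)$ times has a word of length $O(N)$. At level $0$, we choose a tree which extends a maximal tree of the subgraph $Y^c$ covered by the petals of the coefficients (and containing the basepoint).

\subsection{Relators and transitions}

\begin{mylemma}\label{labels}
Let $p\ge1$. Along a petal, two edges with the same $p$-label are more than $p$ apart. A subpath spelling a $p$-piece carries each $p$-label at most three times, and so it crosses each edge of $Y_p$ at most six times.
\end{mylemma}
\begin{proof}
Suppose that two edges at distance $q\le p$ have labels with the same third entry $v$. Then the $q+|v|$ letters after the first edge have period $q$, which contradicts the maximality of $v$.

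Now take two edges in a $p$-piece, and suppose that the second is followed by at least $2p$ letters of the piece. By Lemma \ref{pieces}(i), the third entries of their labels end at the same place, so they have different lengths. Hence all occurrences of a label but the first lie among the last $2p$ edges of the piece, where there is room for at most two.
\end{proof}

Consider an equation $x=yz$. Cutting at the midpoints and at their copies gives $y=y_1y_2$, $z=z_1z_2$ and $x=x_1x_2x_3$. We define three \textbf{relators}, which are loops at the basepoint of $Y_{p_0}$:
$$r_1=x_1y_1^{-1},\qquad r_2=y_2^{-1}x_2z_1^{-1},\qquad r_3=z_2^{-1}x_3.$$
In $\pi_1(Y_{p_0})$ we have
\begin{equation}\label{relators}
x=r_1\,y\,r_2\,z\,r_3.
\end{equation}

\begin{mylemma}\label{shortrelators}
Each relator has length $O(N)$ in every $\pi_1(Y_p)$, and it is trivial in $\pi_1(Y_0)$.
\end{mylemma}
\begin{proof}
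A relator consists of at most four segments, which come in pairs: half of a factor and half of its copy, joined at the midpoint. If the factor has $p$-interior edges, these cancel by Lemma \ref{interior}, and each of the two segments leaves at most two $p$-pieces. If it has none, each segment consists of at most four $p$-pieces. So for $p\ge1$ the relator is homotopic to a concatenation of at most $16$ subpaths of petals spelling $p$-pieces, and Lemma \ref{labels} applies. At level $0$ everything cancels.
\end{proof}

\begin{mylemma}\label{transition}
There is a list, depending only on $N$, of $2^{O(N^3)}$ linear families $\{\sigma_n\}$ between standard free groups. Each has $O(N)$ parameters, and sends every generator to a power word with $O(N)$ powers and with bases of length $O(N)$. Every $q_p$ is equal to some $\sigma_n$ from the list. Moreover, there is a vector $n'$ with entries in $[0,2^N]$ such that $\sigma_n$ and $\sigma_{n'}$ agree on the petals of the coefficients.
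\end{mylemma}
\begin{proof}
Cut $Y_p$ at the basepoint, at the vertices of valence at least three, and at the endpoints of the $p$-flaps. This gives $O(N)$ \textbf{arcs}. We claim that the image of each arc in $Y_{p'}$ has the form $\gamma\delta^n\gamma'$, where $\gamma,\delta,\gamma'$ cross each edge $O(1)$ times, and $n\ge0$ is at most the length of the arc.

If the arc has no edge in $S_p$, its edges remain distinct and we take $n=0$. Otherwise a flap runs over the whole arc, which is therefore the image of a subpath of a petal spelling a $p$-piece. If $p\ge2$ and this is a $p'$-piece, Lemma \ref{labels} gives the claim with $n=0$.

Suppose next that $p\ge2$ and that the least period $q$ satisfies $p'<q\le p$. The first and last $2p$ letters make up at most eight $p'$-pieces, to which Lemma \ref{labels} applies. By Lemma \ref{pieces}(i), no subword of length $2p$ is a $p'$-piece. So on the remaining middle part the $p'$-labels have period $q$, and by Lemma \ref{labels} each occurs at most twice in a period. For $p=1$ the same is true of the whole arc, with $q=1$. Along this part, consider the pairs formed by an oriented edge of $Y_{p'}$ and the position modulo $q$. Each pair determines the next, because the image of $S_p$ is folded. Each oriented edge belongs to at most two pairs. Cutting at the first repetition of a pair proves the claim.

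Each generator of $\pi_1(Y_p)$ is a product of $O(N)$ arcs. Replace each arc by the words of $\gamma,\delta,\gamma'$, and regard its exponent as a parameter. The resulting linear family is specified by $O(N)$ words of length $O(N)$ in $O(N)$ letters. An arc crossed by the petal of a coefficient has length at most $2^N$, so we get $n'$ by setting the other parameters to zero.
\end{proof}

\subsection{Counting the families}

The \textbf{state} at level $p$ is the group $F_r=\pi_1(Y_p)$, together with the list of its elements given by the relators and by the petals of the coefficients. A \textbf{morphism} of states is a homomorphism sending each element of the first list to the corresponding element of the second. Each $q_p$ is a morphism. The listed elements always have length at most $2^{O(N)}$. If $p\ge2^N$, the coefficients are $p$-pieces, so all the listed elements have length $O(N)$. Thus only $2^{O(N^3)}$ states can occur at levels $p\ge2^N$, for all solutions together.

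\begin{proof}[Proof of Proposition \ref{short}]
Call a level $p\ge1$ \textbf{critical} if $p\le2^N$, or if $Y_{p'}$ has smaller rank than $Y_p$. There are $O(N)$ critical levels. At every other level, $q_p$ is an isomorphism. We divide \eqref{chain} into $O(N)$ steps. Starting from the right, we enclose each step in a family, and we bound the number of possibilities as $h$ varies.

\textit{The map $\theta$.} It sends the variables to words of length $O(N)$. There are $2^{O(N^3)}$ possibilities for $\theta$ and the first state.

\textit{A maximal stretch of non-critical levels.} This is an isomorphism from the current state to one of $2^{O(N^3)}$ states. The isomorphisms between two given states form a coset of $\Aut_H(F_r)$, where $H$ is generated by the first list. By Lemma \ref{twists}, this coset is a union of $2^{O(N^2)}$ sets $\alpha\circ\Tw_H(F_r)$, and each of them is a family of morphisms.

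\textit{A critical level.} Choose the linear family and the vector $n'$ of Lemma \ref{transition}, and choose the relators of the next state. By Lemma \ref{shortrelators}, there are $2^{O(N^3)}$ choices. They determine the next state, since its other elements are the images under $\sigma_{n'}$ of known elements. The condition that $\sigma_n$ is a morphism says that certain power words are trivial. These have $2^{O(N)}$ powers, $O(N)$ parameters, and bases of length $O(N)$. By Lemma \ref{exponents}, $q_p$ lies in one of $2^{O(N^2)}$ linear families of morphisms.

\textit{The map $h_0$.} The group $\pi_1(Y^c)$ is generated by part of the basis. Cut $Y^c$ at the basepoint and at its vertices of valence at least three. Each of the $O(N)$ resulting arcs spells a subword of a coefficient or of its inverse, and there are $2^{O(N)}$ such subwords. So there are $2^{O(N^3)}$ possibilities for this part of the basis and for the values of $h_0$ on it. Take the family of all homomorphisms with these values. All its members kill the relators, which are trivial at level $0$, and send the petal of each coefficient $c$ to $c$.

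The composition of the chosen families is a family containing $h$, and it is one of $2^{O(N^4)}$ possibilities. Each of its members has the form $g\circ\theta$, where $g:\pi_1(Y_{p_0})\to\Phi$ kills the relators and takes the right values on the coefficients. By \eqref{relators}, it is a solution of $E$.
\end{proof}

\subsection{Coefficients with few syllables}

A \textbf{syllable} of a reduced word is a maximal subword which is a power of a letter. The number of syllables of $w$ is $\norm w_1$.

\begin{myprop}\label{syllables}
Proposition \ref{short} remains true if we only assume that $\norm c_1\le2^N$ for every coefficient $c$.
\end{myprop}
\begin{proof}
Let $A$ be the set of generators which occur in the coefficients, so that $|A|\le N2^N$. For a reduced word $w$, let $\widetilde w$ be obtained by replacing each syllable $a^{\pm n}$, with $a\in A$ and $n>0$, by a new letter $z_{a,n}^{\pm1}$.

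Take a solution $h$ and a triangle with legs $P,Q,R$. Non-empty legs end in different letters. If no side has a syllable over $A$ which meets two legs, then the rewritten sides satisfy the lifted equations with $\xi=\eta=\zeta=1$. Otherwise, up to symmetry, $P$ ends with a syllable $a^i$ and $Q$ with a syllable $a^{-j}$, where $i,j>0$, while $R$ does not end in $a^{\pm1}$. In this case the lifted equations hold with $\xi=z_{a,i+j}$, $\eta=z_{a,j}^{-1}$ and $\zeta=z_{a,i}^{-1}$.

Retain the new letters which occur in some $c'=\widetilde c$ or in some $\xi,\eta,\zeta$, and replace all others by their values. Let $\Phi'$ be the free product of $\Phi$ and the free group on the retained letters. At most $3N$ retained letters do not occur in the $c'$; we call them \textbf{extra}, and we forget their exponents. The lifted system $E'$, together with the generator $a$ attached to each extra letter, is then one of $2^{O(N^2)}$ possibilities.

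Let $\cR$ consist of the retractions $\Phi'\to\Phi$ which send the letters of the $c'$ to their values, send each extra letter to some power of its generator, and kill each $\xi\eta\zeta$. The last condition is affine in the exponents, so $\cR$ is a linear family. We have $h\in\cR\circ\Sol(E')\subseteq\Sol(E)$ by \eqref{lift}, and Proposition \ref{short} applies to $E'$.
\end{proof}

\section{Arbitrary coefficients}\label{SectionCoefficients}

In this section equations have coefficients in $F$, and degrees are counted as the equations are written. The \textbf{excess} of a finite system is the sum of $\max(d_i-2,0)$ over the degrees $d_i$ of its equations. Let $\nu(T)$ be the least number such that the solution set of every system of excess at most $T$ is a union of at most $\nu(T)$ good sets. Theorem \ref{introA} follows from the next statement.

\begin{mythm}\label{main}
We have $\nu(0)=1$ and $\nu(T)\le2^{O(T^4)}\,\nu(T-1)$ for $T\ge1$. Hence $\nu(T)\le2^{O(T^5)}$.
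\end{mythm}

\subsection{Normalizing the system}

By adding variables, we replace each equation of degree $d_i>3$ by $d_i-2$ equations of degree three. An equation of degree zero is either true or false. An equation of degree one, or of degree two in two different variables, allows us to eliminate a variable. So does $xaxb=1$, which has at most one solution because square roots are unique. The equations of the form $xax^{-1}b=1$ in a given variable together define the empty set, a point, the whole of $F$, or a coset of a maximal cyclic subgroup; in the last case one of them suffices. None of these steps increases the excess. When no further step is possible, a variable which is in no equation of degree three gives a good direct factor of the solution set, and we discard it. This proves that $\nu(0)=1$.

We are left with $t$ equations of degree three, where $1\le t\le T$. Every variable occurs in one of them, and there are at most $3t$ further equations, all of degree two. We write the equations as
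$$x_1a_1x_2a_2x_3a_3=1\qquad\text{or}\qquad x_1a_1x_2a_2=1,$$
with $x_i\in X^{\pm1}$ and with cyclic indices. There are at most $9t$ coefficients $a_i$.

A function $s:X^{\pm1}\to F$ defines the \textbf{change of variables} $x\mapsto s(x)\,x\,s(x^{-1})^{-1}$. It replaces $a_i$ by
\begin{equation}\label{gauge}
s(x_i^{-1})^{-1}\,a_i\,s(x_{i+1}).
\end{equation}
Put $L=2^{40t}$. Consider the least power of two $k$ for which some change of variables gives $\norm{a}_k\le L$ for all coefficients $a$, and perform this change.

Now we make the system triangular. For each term $x_ia_i$ we add a variable equal to $a_i$, a variable $x_i'$, and the triangle $x_ia_ix_i'^{-1}=1$. For an equation of degree three we add the \textbf{main triangle} $x_1'x_2'x_3'=1$. For one of degree two we simply take $x_2'$ to be $x_1'^{-1}$. The resulting system $E$ has size $O(t)$ and at most $10t$ triangles. Every triangle other than the $t$ main ones has a coefficient as a side.

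If $k=1$, Proposition \ref{syllables} finishes the proof. So let $k=2p$. From now on we write $\norm\cdot$ for $\norm\cdot_p$, and we call it the \textbf{norm}. Every coefficient satisfies $\norm{a}_{2p}\le L$, and
\begin{equation}\label{minimal}
\text{no change of variables gives $\norm{a}\le L$ for all coefficients $a$.}
\end{equation}
A word is \textbf{known} if it is a subword of a coefficient or of its inverse.

\subsection{Markers}

Given a set $\cM$ of words of length $6p$, called \textbf{markers}, the \textbf{marks} of a reduced word $w$ are the centres of the occurrences of markers in $w$. The subwords between consecutive marks are the \textbf{blocks} of $w$. We regard each block as a single new letter, and write $\beta(w)$ for the sequence of blocks, which is empty if there are fewer than two marks. If $v$ is a subword of $w$, then $\beta(v)$ is a subword of $\beta(w)$.

\begin{mylemma}\label{markers}
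There is a set $\cM$ of $O(tL)$ markers, closed under inversion and containing no $p$-piece, such that:

(i) Every known word of norm at least $14$ contains a marker.

(ii) For every coefficient $a$, the sequence $\beta(a)$ has $O(tL^2)$ syllables.
\end{mylemma}
\begin{proof}
Cut each coefficient into at most $L$ parts which are $2p$-pieces. A \textbf{window} is a subword of a coefficient which has length $6p$ and starts at a position divisible by $p$. Each window which is not a $2p$-piece is declared a marker. Each window whose least period lies in $(p,2p]$ extends to a bi-infinite word with that period. For each such bi-infinite word, up to shift and inversion, we declare one of its subwords of length $6p$ a marker. Finally we add the inverses. At most $6L$ windows of a coefficient cross a cut, and the windows inside one part all give the same bi-infinite word. So $|\cM|=O(tL)$, and by Lemma \ref{pieces}(i) no marker is a $p$-piece.

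For (i), remove $6p$ letters from each end of the word. What remains is not a $p$-piece, so it has a subword of length at most $3p$ which is not a $p$-piece. This subword lies in three consecutive windows, all contained in the given word. If one of them is not a $2p$-piece, it is a marker. Otherwise their union has length $8p$ and least period in $(p,2p]$, so it contains the marker chosen for its bi-infinite extension.

For (ii), consider the markers which occur inside one part. They all come from the same bi-infinite word. This is not a shift of its own inverse, since no non-trivial element of $F$ is conjugate to its inverse. So only one marker occurs, once in each period, and the blocks between these marks are equal. By Lemma \ref{pieces}(iii), at most $6|\cM|$ occurrences of markers cross any given cut.
\end{proof}

For $\tau\ge32$, let $\cL_\tau$ be the set of reduced words all of whose subwords of norm at most $\tau$ are known. It is closed under subwords and inversion, it contains the coefficients, and it grows as $\tau$ decreases. Adding a letter changes the norm by at most one, so every word of $\cL_\tau$ without marks has norm at most $13$. Put
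$$K=\{\beta(w): w\text{ is known and }\norm w\le\tau\}.$$
The \textbf{value} of a sequence of blocks is their product in $F$. Elements of $K$ have values of norm at most $\tau$.

\begin{mylemma}\label{junction}
(i) If $\tau\le L$, then $K$ has $2^{O(t)}$ elements, each of length $2^{O(t)}$.

(ii) Every block of a word in $\cL_\tau$ is a block of a coefficient or of its inverse.

(iii) If the concatenation $uv$ lies in $\cL_\tau$ and $u$ has a mark, then $\beta(uv)=\beta(u)\,\kappa\,\beta(v)$ with $\kappa\in K$.
\end{mylemma}
\begin{proof}
In a concatenation of at most $\tau$ $p$-pieces, every occurrence of a marker crosses a junction. So there are at most $l=6\tau|\cM|$ marks. A sequence with $m$ syllables has at most $ml^2+1$ distinct subwords of length at most $l$. Thus (i) follows from Lemma \ref{markers}(ii).

The subword spanned by two consecutive occurrences of markers has no marks once its first and last letters are removed. So it has norm at most $15$ and is known, which gives (ii).

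For (iii), let $w$ run from the start of the last marker of $u$ to the end of the first marker of $v$, or to the end of $v$ if there is none. In the same way $\norm w\le28$, so $w$ is known, and we take $\kappa=\beta(w)$.
\end{proof}

\subsection{Cutting a solution}

Fix a solution $h$ of $E$. For a leg $P$, let $k_\tau(P)$ be its longest suffix in $\cL_\tau$. The set of legs with $\norm{k_\tau(P)}>\tau$ grows as $\tau$ decreases, and there are at most $30t$ legs. Hence there is a power of two $\tau$, with $2^5\le\tau\le2^{30t+5}$, for which this set is the same at $\tau$ and at $2\tau$. Fix this $\tau$ and write $k(P)=k_\tau(P)$. Then every leg is either \textbf{short}, meaning that $\norm{k(P)}\le\tau$, or \textbf{long}, meaning that $\norm{k(P)}>2\tau$.

A \textbf{stretch} of a reduced word $w$ is an interval of $w$ which is maximal among those spelling words of $\cL_\tau$, and which has norm greater than $2\tau$. Stretches may overlap, but none contains another, so we can list them from left to right as $I_1,\dots,I_m$. Each of them has marks. Let $u_j$ and $v_j$ be the prefixes of $w$ which end at the first and the last mark of the word $I_j$. Put $v_0=1$ and $u_{m+1}=w$. The \textbf{gaps} of $w$ are the elements $g_j=v_j^{-1}u_{j+1}\in F$. We introduce a letter $[g]$ for each $g\in F$, and define the sequence
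$$\rho(w)=[g_0]\,\beta(I_1)\,[g_1]\,\cdots\,\beta(I_m)\,[g_m].$$
If we give $[g]$ the value $g$, then $\rho(w)$ has value $w$. Inverse blocks, and inverse gaps, are regarded as inverse letters, and $[1]$ represents the identity. Thus $\rho(w^{-1})=\rho(w)^{-1}$.

A coefficient is either a single stretch or has norm at most $2\tau$. In both cases its gaps have norm at most $2\tau$. For a leg $P$, let $\widehat P$ be $\rho(P)$ without its last letter.

\begin{mylemma}\label{triangle}
Let $PQ^{-1}$ be a side of a triangle, with legs $P,Q$. Then, as sequences,
$$\rho(PQ^{-1})=\widehat P\,\xi\,\widehat Q^{-1},$$
where $\xi$ has the form $\kappa$ or $\kappa[g]\kappa'$, and each of $\kappa,\kappa'$ is a concatenation of two elements of $K$.
\end{mylemma}
\begin{proof}
Call the point between $P$ and $Q^{-1}$ the centre. Maximality of an interval can be tested by adding one letter at either end. So the stretches of $PQ^{-1}$ which do not touch the centre are exactly the stretches of $P$ and of $Q^{-1}$ which do not touch it. The word $P$ has one more stretch, namely $k(P)$, if it is long, and none if it is short. The same holds for $Q$.

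Let $uv$ be a maximal interval in $\cL_\tau$ which touches the centre, with $u$ a suffix of $P$ and $v$ a prefix of $Q^{-1}$. Suppose that $\norm u>\tau$. Then $P$ is long, and every subword of $k(P)v$ of norm at most $\tau$ lies in $k(P)$ or in $uv$. So $k(P)v\in\cL_\tau$, and $u=k(P)$ by maximality. Symmetrically, if $\norm v>\tau$, then $Q$ is long and $v=k(Q)^{-1}$. Hence every stretch touching the centre extends $k(P)$ with $P$ long, or extends $k(Q)^{-1}$ with $Q$ long.

Conversely, if $P$ is long, then $k(P)$ lies in exactly one stretch, of the form $k(P)v$. If $\norm v>\tau$, this stretch is $k(P)k(Q)^{-1}$, and Lemma \ref{junction}(iii) gives $\xi\in K$. Otherwise $\beta(v)\in K$, and the same lemma shows that $\beta(k(P)v)$ is $\beta(k(P))$ followed by two elements of $K$. The same applies to $Q$. So, unless the two stretches coincide, we have $\xi=\kappa[g]\kappa'$, where $\kappa$ is empty if $P$ is short and $\kappa'$ is empty if $Q$ is short.
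\end{proof}

We call $g$ the \textbf{central gap} of the side, when it exists. Retain the letters of the central gaps and of the gaps of the coefficients, and replace all other letters $[g]$ by $g$. Let $\Phi'$ be the free product of $F$ and the free group on the retained letters and the blocks of the coefficients. Lemma \ref{triangle} gives elements $\xi,\eta,\zeta\in\Phi'$ for each triangle. Together with the elements $a'=\rho(a)$, they define a lifted system $E'$, and $x\mapsto\rho(h(x))$ is one of its solutions.

Let $\cR$ be the set of retractions $\Phi'\to F$ which send the blocks and the gaps of the coefficients to their values, and which kill each $\xi\eta\zeta$. It contains the map sending every letter to its value. By \eqref{lift},
\begin{equation}\label{cover}
h\in\cR\circ\Sol(E')\subseteq\Sol(E).
\end{equation}

\begin{mylemma}\label{fewlifts}
As $h$ varies, there are $2^{O(t^2)}$ possibilities for the pair $(E',\cR)$, up to renaming the letters of the central gaps. For each of them, $\Sol(E')$ is a union of $2^{O(t^4)}$ families.
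\end{mylemma}
\begin{proof}
The markers do not depend on $h$, and the sequences $\rho(a)$ depend only on $\tau$. The pair is determined by $\tau$, by $O(t)$ elements of $K$, and by saying which central gaps exist, which are trivial, and which are equal or inverse to one another or to a gap of a coefficient. The actual values of the central gaps are not needed. So the first statement follows from Lemma \ref{junction}(i). By that lemma and Lemma \ref{markers}(ii), all the coefficients of $E'$ have $2^{O(t)}$ syllables, and Proposition \ref{syllables} applies.
\end{proof}

\subsection{The excess decreases}

Call a gap \textbf{free} if its letter is retained and does not have the same image under all members of $\cR$. Trivial gaps and gaps of coefficients are not free. Up to constant coordinates, $\cR$ is the solution set of a system over $F$ whose variables are the free gaps. This system has one equation $\xi\eta\zeta=1$ for each triangle, and its degree is the number of sides with a free central gap. Only a main triangle can give an equation of degree three.

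\begin{myprop}\label{progress}
Some main triangle has a side without a free central gap. Hence $\cR$ is a union of at most $\nu(t-1)$ good sets.
\end{myprop}
\begin{proof}
Suppose that every side of every main triangle has a free central gap. We will contradict \eqref{minimal}. Give $F$ the distance $\norm{A^{-1}B}$. If $\rho(A^{-1}B)$ has a free gap, let $f(A,B)$ be $A$ multiplied by the value of the part of this sequence before its first free gap.

Place a triangle in $F$, with vertices $A,B,C$ and with legs $P,Q,R$ starting from them. The sides $AB$, $BC$, $CA$ give the sequences $\widehat P\xi\widehat Q^{-1}$, $\widehat Q\eta\widehat R^{-1}$, $\widehat R\zeta\widehat P^{-1}$. Suppose that $BC$ is a coefficient. Then $\widehat Q,\eta,\widehat R$ have no free gaps. Moreover $\xi$ has a free gap if and only if $\zeta$ does, because an equation of degree one determines its variable. So $AB$ has a free gap if and only if $AC$ does. Every variable $x_i$ occurs in an equation of degree three, so it follows that all the words $h(x_i)$ and $h(x_i')$ have free gaps. We claim the following.

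(a) If the triangle is main, or if $BC$ is a coefficient, then $f(A,B)$ and $f(A,C)$ are at distance at most $4\tau$.

(b) If $BC$ is a coefficient, then $f(B,A)$ and $f(C,A)$ are at distance at most $10\tau$.

In (a), the two points coincide if $\widehat P$ has a free gap. Otherwise both central gaps are free, and both points are within $2\tau$ of the point reached from $A$ by reading $\widehat P$.

In (b), suppose first that the central gaps are not free. Then both points are the end of the last free gap of $\widehat P$. If the central gaps are free, the two points are within $2\tau$ of the points reached from $B$ by reading $\widehat Q$ and from $C$ by reading $\widehat R$. These differ by the value of $\eta$. Its norm is at most $6\tau$, since a gap in $\eta$ is a gap of a coefficient.

Now put $s(x)=f(1,h(x))$ for each variable of the normalized system and for its inverse. Given an equation, let $V_i=h(x_1')\cdots h(x_i')$ and $W_i=V_{i-1}h(x_i)$, so that $V_i=W_ia_i$. The new coefficient \eqref{gauge} is $f(W_i,V_{i-1})^{-1}f(V_i,W_{i+1})$. In the sequence of points
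$$f(W_i,V_{i-1}),\qquad f(V_i,V_{i-1}),\qquad f(V_i,V_{i+1}),\qquad f(V_i,W_{i+1})$$
the successive distances are at most $10\tau$, $4\tau$ and $4\tau$, by (b), (a) and (a). For an equation of degree two the middle distance is zero, because $V_{i-1}=V_{i+1}$. So every new coefficient has norm at most $18\tau\le2^{30t+10}\le L$, which contradicts \eqref{minimal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{cover} and Lemma \ref{fewlifts}, the set $\Sol(E)$ is a union of $2^{O(t^2)}$ sets $\cR\circ\Sol(E')$. Each $\Sol(E')$ is a union of $2^{O(t^4)}$ families. By Proposition \ref{progress}, each $\cR$ is a union of at most $\nu(t-1)$ good sets. A good set composed with a family is good, and the recursion follows.
\end{proof}

\section{Hyperbolic groups, limit quotients and surfaces}\label{SectionApplications}

\subsection{Equations in a hyperbolic group}

Recall that $\pi:F\to\Gamma$ is an epimorphism onto a torsion-free hyperbolic group. We use the canonical representatives of E.~Rips and Z.~Sela.

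\begin{mythm}[{\cite[Section 4]{RS}}]\label{canonical}
There are a constant $C$ and set-theoretic sections $\theta_1,\theta_2,\dots:\Gamma\to F$ of $\pi$ with the following property. Given $q$ triples $(g_1,g_2,g_3)$ in $\Gamma$ with $g_1g_2g_3=1$, there is $m\le Cq$ such that each triple satisfies
$$\theta_m(g_1)=P\xi Q^{-1},\qquad\theta_m(g_2)=Q\eta R^{-1},\qquad\theta_m(g_3)=R\zeta P^{-1}$$
for some $P,Q,R\in F$ and some $\xi,\eta,\zeta\in F$ of length at most $Cq$ with $\pi(\xi\eta\zeta)=1$.
\end{mythm}

\begin{mythm}\label{hyperbolic}
The solution set of a system of degree $d$ over $\Gamma$ has at most $2^{C_\Gamma d^5}$ irreducible components, where $C_\Gamma$ depends only on $\Gamma$.
\end{mythm}
\begin{proof}
Make the system triangular, with $q=O(d)$ triangles and $O(d)$ coefficients. We can avoid inverses of variables, by adding a variable $\bar x$ and a triangle $x\cdot\bar x\cdot1=1$ for each variable $x$ which occurs. Consider all choices of $m$, and of $\xi,\eta,\zeta$ for each triangle, which satisfy the bounds of Theorem \ref{canonical} and the condition $\pi(\xi\eta\zeta)=1$. Their number is at most $2^{C'd^2}$, with $C'$ depending on $\Gamma$ and $\pi$.

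Each choice defines a lifted system over $F$ of degree $O(d)$, with $c'=\theta_m(c)$. Its solutions project to solutions over $\Gamma$, and by Theorem \ref{canonical} every solution over $\Gamma$ arises from some choice. Theorem \ref{main} applies to the lifted systems, however long the words $\theta_m(c)$ are. By the definition of our topology, good sets project to Zariski irreducible sets. Finally, a union of $n$ irreducible sets has at most $n$ irreducible components.
\end{proof}

\begin{myrmk}
The same bound holds after intersecting with an arbitrary Zariski open set and forgetting some of the variables, since these operations send irreducible sets to irreducible or empty ones. In particular, if the resulting set is finite, it has at most $2^{C_\Gamma d^5}$ elements, whatever inequations are used. The rigid solutions of \cite{Sela3} form a set of this kind.
\end{myrmk}

A group is \textbf{fully residually $\Gamma$} if each of its finite subsets is mapped injectively by some homomorphism to $\Gamma$. When $\Gamma$ is free and non-abelian, the finitely generated groups with this property are the limit groups.

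\begin{mycor}\label{limitquotients}
Let $G$ have a finite presentation whose relators have total length $d$. Then $G$ has at most $2^{C_\Gamma d^5}$ fully residually $\Gamma$ quotients $G_i$ such that every homomorphism from $G$ to a fully residually $\Gamma$ group factors through one of them.
\end{mycor}
\begin{proof}
Let $W_i$ be the components of $\Hom(G,\Gamma)$, let $K_i=\bigcap_{h\in W_i}\ker h$, and put $G_i=G/K_i$. Finitely many non-trivial elements of $G_i$ define proper closed subsets of $W_i$, which cannot cover it. So $G_i$ is fully residually $\Gamma$. Suppose that a homomorphism $\varphi$ to a fully residually $\Gamma$ group does not factor through any $G_i$, and choose $k_i\in K_i$ with $\varphi(k_i)\ne1$. Then some homomorphism $G\to\Gamma$ kills no $k_i$, and so it lies in no $W_i$, which is impossible.
\end{proof}

\subsection{Products of commutators}

Let $S_g$ be the orientable surface of genus $g$ with one boundary component, based on the boundary. The solutions of $[x_1,y_1]\cdots[x_g,y_g]=c$ in $F$ are the homomorphisms $h:\pi_1(S_g)\to F$ sending the boundary to $c$. An essential or boundary-parallel simple closed curve $\gamma$ splits $\pi_1(S_g)$ over a cyclic group. Let $z\in F$ commute with $h(\gamma)$. The corresponding \textbf{fractional Dehn twist} \cite{BF} conjugates $h$ by $z$ on the side away from the boundary if $\gamma$ separates. Otherwise it multiplies the image of the stable letter by $z$.

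\begin{mythm}\label{surfaces}
For every $c\in F$, the solutions of $[x_1,y_1]\cdots[x_g,y_g]=c$ fall into at most $2^{O(g^5)}$ classes under the equivalence relation generated by fractional Dehn twists.
\end{mythm}
\begin{proof}
By Theorem \ref{main}, it is enough to show that the points of a line $\{h_n\}$ of solutions are equivalent. Write its bases as conjugates of powers of elements $z_1,\dots,z_s$, which are not proper powers and are pairwise non-conjugate up to inversion. Let
$$\widetilde F=\gen{F,t_1,\dots,t_s\mid[t_j,z_j]=1\text{ for all }j},$$
and let $r_n:\widetilde F\to F$ be the retraction with $r_n(t_j)=z_j^n$. Since $\pi_1(S_g)$ is free, there is a homomorphism $\widetilde h$ to $\widetilde F$ with $h_n=r_n\circ\widetilde h$ for all $n$. The normal form of a non-trivial element of $\widetilde F$ is sent by $r_n$ to a simplified power word, so the $r_n$ have no common kernel. Hence $\widetilde h$ sends the boundary to $c$.

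The group $\widetilde F$ is the fundamental group of a rose with $s$ annuli attached, where both ends of the $j$-th annulus are glued along $z_j$. Represent $\widetilde h$ by a map which sends the boundary to the rose and is transverse to the core circles of the annuli. The preimage of these circles is a union of disjoint simple closed curves. Represent $r_n$ by a retraction which differs from that for $r_0$ only in thin collars of the circles, where it wraps each transverse arc $n$ times around $z_j$.

The resulting maps representing $h_0$ and $h_n$ differ only in disjoint collars of the curves. Change one into the other, one collar at a time. Each change inserts, across a curve, a loop which commutes with the image of that curve. It has no effect on the homomorphism if the curve bounds a disc, and otherwise it is a fractional Dehn twist.
\end{proof}

The function $f_F(g)$ of \cite{BF} is the supremum over $c$ of the number of classes which consist of injective homomorphisms. Together with their lower bound, we obtain $2^g\le f_F(g)\le2^{O(g^5)}$ for every non-abelian $F$.

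\section{Examples}\label{SectionExamples}

In this section $F=\gen{a,b}$.

\subsection{Exponentially many components}

The equation $[x,a]=1$ gives $x=a^n$. The equation $[x,bxa^{-1}b^{-1}]=1$ then says that $a^n$ commutes with $ba^{n-1}b^{-1}$, which happens exactly for $n=0,1$. This system has degree at most $6$. Taking $k$ copies in different variables gives a system of degree at most $6k$ with $2^k$ components. Thus the logarithm of the best bound in Theorem \ref{introA} lies between a linear function of $d$ and $Cd^5$.

\subsection{A fixed number of variables}

The elements $[x,a^ib]$, for $1\le i\le2^m$, freely generate a subgroup of $F*\gen x$. Their balanced iterated commutator is therefore a non-trivial equation, and its degree is at most $2\cdot4^m$. It is satisfied by every element of the $2^m$ subgroups $\gen{a^ib}$. The components of a non-trivial equation in one variable are points and cosets of cyclic subgroups \cite{CR}, so each of these maximal cyclic subgroups is a component. Taking $k$ copies, we see that for $k$ fixed the number of components can grow like $d^{k/2}$. Over a field the number of components is polynomial in the degree when the number of variables is fixed. Our argument does not decide whether this is also true here.

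\begin{myquest}
Is there, for every $k$, a constant $C_k$ such that a system of degree $d\ge2$ in $k$ variables over a free group has at most $d^{C_k}$ irreducible components?
\end{myquest}

\begin{thebibliography}{BMR99}

\bibitem[Asc22a]{Ascari1} D.~Ascari. Ideals of equations for elements in a free group and Stallings folding. arXiv preprint, 2022.

\bibitem[Asc22b]{Ascari2} D.~Ascari. Ideals of equations for elements in a free group and context-free languages. arXiv:2211.10276.

\bibitem[Bau62]{Baumslag} G.~Baumslag. On generalised free products. \textit{Math. Z.} 78, 1962.

\bibitem[BF05]{BF} M.~Bestvina and M.~Feighn. Counting maps from a surface to a graph. \textit{Geom. Funct. Anal.} 15, 2005.

\bibitem[BMR99]{BMR} G.~Baumslag, A.~Myasnikov and V.~Remeslennikov. Algebraic geometry over groups I. \textit{J. Algebra} 219, 1999.

\bibitem[BT68]{BT} G.~Baumslag and T.~Taylor. The centre of groups with one defining relator. \textit{Math. Ann.} 175, 1968.

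\bibitem[CR00]{CR} I.~Chiswell and V.~Remeslennikov. Equations in free groups with one variable I. \textit{J. Group Theory} 3, 2000.

\bibitem[Del96]{Delzant} T.~Delzant. D\'ecomposition d'un groupe en produit libre ou somme amalgam\'ee. \textit{J. Reine Angew. Math.} 470, 1996.

\bibitem[DJP16]{DJP} V.~Diekert, A.~Je\.z and W.~Plandowski. Finding all solutions of equations in free groups and monoids with involution. \textit{Inform. and Comput.} 251, 2016.

\bibitem[Dun85]{Dunwoody} M.~Dunwoody. The accessibility of finitely presented groups. \textit{Invent. Math.} 81, 1985.

\bibitem[FJ21]{FJ} R.~Ferens and A.~Je\.z. Solving one variable word equations in the free group in cubic time. arXiv:2101.06201.

\bibitem[FR40]{FR} D.~Fouxe-Rabinovitch. \"Uber die Automorphismengruppen der freien Produkte I, II. \textit{Mat. Sbornik} 8, 1940, and 9, 1941.

\bibitem[FW65]{FW} N.~Fine and H.~Wilf. Uniqueness theorems for periodic functions. \textit{Proc. Amer. Math. Soc.} 16, 1965.

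\bibitem[GL15]{GL} V.~Guirardel and G.~Levitt. Splittings and automorphisms of relatively hyperbolic groups. \textit{Groups Geom. Dyn.} 9, 2015.

\bibitem[Gub86]{Guba} V.~Guba. Equivalence of infinite systems of equations in free groups and semigroups to finite subsystems. \textit{Mat. Zametki} 40, 1986.

\bibitem[Hei83]{Heintz} J.~Heintz. Definability and fast quantifier elimination in algebraically closed fields. \textit{Theoret. Comput. Sci.} 24, 1983.

\bibitem[Je\.z16]{Jez} A.~Je\.z. Recompression: a simple and powerful technique for word equations. \textit{J. ACM} 63, 2016.

\bibitem[KK19]{KK} D.~Kempa and T.~Kociumaka. String synchronizing sets: sublinear-time BWT construction and optimal LCE data structure. \textit{Proc. STOC}, 2019.

\bibitem[KM98]{KM98} O.~Kharlampovich and A.~Myasnikov. Irreducible affine varieties over a free group I, II. \textit{J. Algebra} 200, 1998.

\bibitem[KM06]{KM06} O.~Kharlampovich and A.~Myasnikov. Elementary theory of free non-abelian groups. \textit{J. Algebra} 302, 2006.

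\bibitem[Kor02]{Korkmaz} M.~Korkmaz. Mapping class groups of nonorientable surfaces. \textit{Geom. Dedicata} 89, 2002.

\bibitem[Lic65]{Lickorish} W.~B.~R.~Lickorish. On the homeomorphisms of a non-orientable surface. \textit{Proc. Cambridge Philos. Soc.} 61, 1965.

\bibitem[Mak82]{Makanin} G.~Makanin. Equations in a free group. \textit{Izv. Akad. Nauk SSSR Ser. Mat.} 46, 1982.

\bibitem[Ols93]{Olshanskii} A.~Yu.~Ol'shanskii. On residualing homomorphisms and $G$-subgroups of hyperbolic groups. \textit{Internat. J. Algebra Comput.} 3, 1993.

\bibitem[Pla04]{Plandowski} W.~Plandowski. Satisfiability of word equations with constants is in PSPACE. \textit{J. ACM} 51, 2004.

\bibitem[Raz84]{Razborov} A.~Razborov. On systems of equations in a free group. \textit{Izv. Akad. Nauk SSSR Ser. Mat.} 48, 1984.

\bibitem[RS95]{RS} E.~Rips and Z.~Sela. Canonical representatives and equations in hyperbolic groups. \textit{Invent. Math.} 120, 1995.

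\bibitem[RV21]{RV} A.~Rosenmann and E.~Ventura. Dependence over subgroups of free groups. arXiv preprint, 2021.

\bibitem[Sel01]{Sela1} Z.~Sela. Diophantine geometry over groups I: Makanin--Razborov diagrams. \textit{Publ. Math. IH\'ES} 93, 2001.

\bibitem[Sel05]{Sela3} Z.~Sela. Diophantine geometry over groups III: rigid and solid solutions. \textit{Israel J. Math.} 147, 2005.

\bibitem[Sel09]{Sela7} Z.~Sela. Diophantine geometry over groups VII: the elementary theory of a hyperbolic group. \textit{Proc. London Math. Soc.} 99, 2009.

\bibitem[Sta83]{Stallings} J.~Stallings. Topology of finite graphs. \textit{Invent. Math.} 71, 1983.

\end{thebibliography}

\end{document}
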